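\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\mass}{mass}

\title{The Exact Strong and Weak Type Ranges of\\ Multilinear Mikhlin Multipliers Singular along a Subspace}
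\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given any subspace, degenerate or not, we determine the exponents $1<p_j\le\infty$ for which all multilinear Mikhlin multipliers singular along it are of strong type, and those for which they are all of weak type. In particular, we prove weak type bounds on the boundary of the range in every rank. We also show that the restriction $k<n/2$ of Muscalu, Tao and Thiele is necessary for every subspace.
\end{abstract}

\section{Introduction}

Fix $n\ge2$ and a proper subspace $\Gamma'$, of dimension $k$, of the hyperplane
\[
\Gamma:=\{\xi\in\R^n:\ \xi_1+\dots+\xi_n=0\}.
\]
Write $\cM(\Gamma')$ for the space of smooth functions $m$ on $\Gamma\setminus\Gamma'$ such that
\begin{equation}\label{eq:mikhlin}
|\partial^\beta m(\xi)|\le C_\beta\dist(\xi,\Gamma')^{-|\beta|}
\end{equation}
for all multi-indices $\beta$. Such a symbol acts on Schwartz functions by
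\[
T_m(f_1,\dots,f_{n-1})(x):=\int_\Gamma m(\xi)\prod_{j=1}^{n-1}\hat f_j(\xi_j)e^{2\pi ix\xi_j}\,d\xi_1\cdots d\xi_{n-1}.
\]
Unless stated otherwise, the exponents satisfy
\begin{equation}\label{eq:holder}
1<p_1,\dots,p_{n-1}\le\infty,\qquad \frac1p:=\sum_{j=1}^{n-1}\frac1{p_j}>0,\qquad \frac1{p_n}:=1-\frac1p .
\end{equation}
We ask when every $T_m$ maps $L^{p_1}\times\dots\times L^{p_{n-1}}$ into $L^p$, or into $L^{p,\infty}$.

Suppose first that $\Gamma'$ is nondegenerate, meaning that any $k$ coordinates parametrize it. Muscalu, Tao and Thiele \cite{MTT}, extending the work of Lacey and Thiele \cite{LT} on the bilinear Hilbert transform, proved the strong bound when
\begin{equation}\label{eq:MTT}
\sum_{j=1}^n\max\Big(\frac12,\frac1{p_j}\Big)<n-k .
\end{equation}
This forces $k<n/2$. Vandanjon \cite[Theorems 1.3 and 1.4]{V} recently obtained strong bounds for degenerate subspaces. The range in the second of these theorems is described by a convex set $\Xi_{\Gamma'}$, whose nonemptiness is characterized in \cite{V} for $k\le2$.

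Sharp results are known in the nondegenerate bilinear case $n=3$, $k=1$, where \eqref{eq:MTT} reads $p>2/3$. Counterexamples for $p<2/3$ are due to Lacey \cite{L} for model sums and to Culiuc, Di Plinio and Ou \cite{CDO} for symbols. At $p=2/3$, after the estimates with logarithmic losses of \cite{DT}, Di Plinio \cite{D} proved the weak type bound for the whole class. Hu \cite{H} proved it independently for the bilinear Hilbert transform. To our knowledge, no such endpoint bound was known in higher rank.

There are also subspaces with no bounds at all. Kesler \cite{K2} showed this for the line spanned by $(1,-1,0)$, and \cite[Section 7]{V} treats the line spanned by $(1,-1,0,\dots,0)$, in the Banach range. Following Muscalu \cite{M}, Kesler \cite{K1} found unbounded symbols for certain nondegenerate subspaces with $k\ge n/2+1$. He asked whether such symbols exist when $k=\lceil n/2\rceil$, and whether they exist for generic subspaces of that dimension \cite[Questions 2 and 3]{K1}.

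We solve the strong and the weak type problem for every $\Gamma'$ and all exponents \eqref{eq:holder}. The answer involves the following quantities.

\begin{definition}
For $S\subset[n]:=\{1,\dots,n\}$, let $\R^S$ be the space of vectors in $\R^n$ that vanish outside $S$. Set
\[
d(S):=\dim(\Gamma'\cap\R^S),\qquad \alpha_j:=\min\Big(\frac12,1-\frac1{p_j}\Big)\in\Big(0,\frac12\Big].
\]
For a vector $\gamma\in\R^n$ we write $\gamma(S):=\sum_{j\in S}\gamma_j$.
\end{definition}

\begin{theorem}\label{th:main}
Let $\Gamma'$ be any proper subspace of $\Gamma$, and assume \eqref{eq:holder}.
\begin{enumerate}
\item[(a)] $T_m:L^{p_1}\times\dots\times L^{p_{n-1}}\to L^p$ is bounded for every $m\in\cM(\Gamma')$ if and only if
\begin{equation}\label{eq:strong}
d(S)<\alpha(S)\qquad\text{for all nonempty }S\subset[n].
\end{equation}
\item[(b)] $T_m:L^{p_1}\times\dots\times L^{p_{n-1}}\to L^{p,\infty}$ is bounded for every $m\in\cM(\Gamma')$ if and only if
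\begin{equation}\label{eq:weak}
d(S)\le\alpha(S)\quad\text{and}\quad 2d(S)<\#S\qquad\text{for all nonempty }S\subset[n].
\end{equation}
\end{enumerate}
The bounds depend on $m$ only through finitely many of the constants in \eqref{eq:mikhlin}.
\end{theorem}

When the second condition in \eqref{eq:weak} fails, a single symbol violates all the estimates.

\begin{theorem}\label{th:none}
Suppose that $2d(S)\ge\#S$ for some nonempty $S\subset[n]$. Then there is $m\in\cM(\Gamma')$ such that $T_m$ does not map $L^{p_1}\times\dots\times L^{p_{n-1}}$ into $L^{p,\infty}$, where $1/p=\sum_{j<n}1/p_j$, for any $1\le p_1,\dots,p_{n-1}\le\infty$.
\end{theorem}

With $S=[n]$, this applies to every proper subspace of dimension $k\ge n/2$, and it answers both questions of Kesler. For nondegenerate $\Gamma'$ we have $d(S)=\max(0,k-n+\#S)$, and the conditions for $S=[n]$ imply all the others. This gives the following completion of the theorem of \cite{MTT}.

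\begin{corollary}
Let $\Gamma'$ be nondegenerate. All $T_m$ are of strong type exactly in the range \eqref{eq:MTT}. They are all of weak type exactly when $k<n/2$ and $\sum_{j=1}^n\max(1/2,1/p_j)\le n-k$.
\end{corollary}

The sufficiency of \eqref{eq:strong} is an explicit form of \cite[Theorem 1.4]{V}; see Remark \ref{rem:V}. We reprove it because part (b) needs a more flexible version of the underlying estimate. What is new is the weak type bound on the boundary and the necessity of all the conditions, apart from the cases recalled above.

The theorems concern the whole class $\cM(\Gamma')$, and particular symbols can do better. The bilinear Hilbert transform is bounded below $2/3$ \cite{CYYZ}, and an $L^3$ bound for the trilinear Hilbert transform, where $n=4$ and $k=2$, is given in \cite{O}. By Theorem \ref{th:none}, the latter bound does not extend to the corresponding Mikhlin class. We do not treat inputs in $L^1$ in Theorem \ref{th:main}; further obstructions appear there \cite{AG}.

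The main work lies in part (b). Each set $S$ with $d(S)=\alpha(S)$ makes one geometric series in the usual argument diverge. A minimal such set contains two inputs with $p_j<2$, and splitting these by height restores convergence. A larger set need not contain any further input of this kind. To deal with it, we cut frequency space into windows whose lengths are dictated by the inputs in the minimal sets. A non-endpoint estimate applies inside each window, and the windows are summed by a Brascamp--Lieb inequality.

Section 2 contains the linear algebra and two examples. Section 3 reduces $T_m$ to a model form, and Section 4 collects the facts about tiles that we need. The strong bounds are proved in Section 5 and the weak bounds in Section 6. Section 7 contains the counterexamples.

Implicit constants may depend on $\Gamma'$, on the exponents and on finitely many $C_\beta$. We write $M$ for the Hardy--Littlewood maximal operator and $M_qf:=(M|f|^q)^{1/q}$. We use the Fefferman--Stein inequalities \cite{FS}: for $1<q,r<\infty$, $M$ is bounded on $L^q(\ell^r)$ and from $L^1(\ell^r)$ to $L^{1,\infty}(\ell^r)$.

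\section{The geometry of the singularity}

Let $V$ be a subspace of $\R^n$. As in \cite{V}, we call $B\subset[n]$ a \emph{good direction} of $V$ if the coordinate projection $V\to\R^B$ is bijective. In that case there are unique coefficients with
\begin{equation}\label{eq:coeff}
\xi_j=\sum_{i\in B}c_{ji}\xi_i\qquad(\xi\in V,\ j\in[n]).
\end{equation}
We say that $B$ is \emph{adapted} to $u\in[0,\infty)^n$ if $u_i\le u_j$ whenever $c_{ji}\ne0$. To find such a $B$, go through the coordinates in order of increasing $u_j$ and keep those that are independent, on $V$, of the previous ones.

A vector $\gamma\in(0,1]^n$ \emph{dominates} $V$ if $\dim(V\cap\R^S)\le\gamma(S)$ for all $S$. It dominates $V$ \emph{strictly} if the inequality is strict for all nonempty $S$. The next lemma is classical. Parts (i) and (ii) go back to Edmonds \cite{E}, and (iii) is a discrete Brascamp--Lieb inequality; compare \cite{BCCT}.

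\begin{lemma}\label{lem:greedy}
Let $\gamma$ dominate $V$.
\begin{enumerate}
\item[(i)] If $B$ is adapted to $u$, then $u(B)\le\gamma\cdot u$.
\item[(ii)] There is a convex combination $\sum_B\theta_B\one_B$ over the good directions which is at most $\gamma$ in each coordinate.
\item[(iii)] If $\mathcal Z\subset\Z^n$ lies within distance $O(1)$ of $V$, then
$\sum_{\nu\in\mathcal Z}\prod_j|g_j(\nu_j)|\lesssim\prod_j\|g_j\|_{\ell^{1/\gamma_j}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_t=\{j:u_j>t\}$. A vector of $V$ that vanishes on $B\setminus S_t$ vanishes outside $S_t$. Hence $\#(B\cap S_t)=\dim(V\cap\R^{S_t})\le\gamma(S_t)$, and integration over $t>0$ gives (i).

If (ii) failed, a hyperplane would separate $\gamma$ from $\mathrm{conv}\{\one_B\}+[0,\infty)^n$. This would give $u\ge0$ with $\gamma\cdot u<u(B)$ for all $B$, contrary to (i).

For (iii), normalize so that $h_j=|g_j|^{1/\gamma_j}$ has sum $1$. By (ii) and the inequality of arithmetic and geometric means, $\prod_jh_j(\nu_j)^{\gamma_j}\le\sum_B\theta_B\prod_{j\in B}h_j(\nu_j)$. It remains to note that $(\nu_j)_{j\in B}$ determines $\nu\in\mathcal Z$ up to $O(1)$ choices.
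\end{proof}

\begin{remark}\label{rem:V}
The hypothesis of \cite[Theorem 1.4]{V} asks for a convex combination $\beta=\sum_B\theta_B\one_B$ over the good directions of $\Gamma'$ with $\beta_j<\alpha_j$ for all $j$, and with $\beta_j>0$ unless $\xi_j$ vanishes on $\Gamma'$. This implies \eqref{eq:strong}, since $\#(B\cap S)\ge d(S)$ for every $B$. Conversely, under \eqref{eq:strong}, apply Lemma \ref{lem:greedy}(ii) to $(1-\varepsilon)\alpha$ and perturb the $\theta_B$ to make them positive. In the same way, in every rank, $\Xi_{\Gamma'}$ is nonempty exactly when $2d(S)<\#S$ for all nonempty $S$.
\end{remark}

We call a nonempty set $S$ \emph{tight} if $d(S)=\alpha(S)$.

\begin{lemma}\label{lem:tight}
\begin{enumerate}
\item[(i)] If $\alpha(S)\le d(S)<\#S/2$, then $p\le2/3$, $\alpha_n=1/2$, and $S$ contains at least two indices with $\alpha_j<1/2$.
\item[(ii)] Assume \eqref{eq:weak} and that a tight set exists. Then the minimal tight sets $S_1,\dots,S_b$ are disjoint, their union $S_*$ is tight, and $\Gamma'\cap\R^{S_*}=\bigoplus_i(\Gamma'\cap\R^{S_i})$. Moreover, with $D:=[n]\setminus S_*$, the vector $(\alpha_j)_{j\in D}$ dominates the projection of $\Gamma'$ to $\R^D$.
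\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\sum_{j\in S}(1/2-\alpha_j)\ge1/2$, and each term is less than $1/2$. So at least two terms are positive. In particular $p_j<2$ for some $j<n$, whence $p<2$ and $\alpha_n=1/2$. Each positive term equals $1/p_j-1/2$, so $1/p\ge3/2$.

(ii) We have $d(S)+d(S')\le d(S\cup S')+d(S\cap S')$. Hence unions and nonempty intersections of tight sets are tight. This gives the first two claims, and the third follows by comparing dimensions. For $S\subset D$, the vectors of the projection that are supported in $S$ form a space of dimension $d(S\cup S_*)-d(S_*)\le\alpha(S)$.
\end{proof}

\begin{example}
Let $\Gamma'$ be spanned by $(1,1,-2,0,0,0)$ and $(0,0,0,1,1,-2)$; this is the subspace $\Gamma_2'$ of \cite{V}. The weak bound holds exactly when $\sum_{j\in S}\max(1/2,1/p_j)\le2$ for $S=\{1,2,3\}$ and $S=\{4,5,6\}$. The strong bound holds exactly when both inequalities are strict.
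\end{example}

\begin{example}
Let $\Gamma'$ be spanned by $(1,1,-2,0,0)$ and $(0,0,1,1,-2)$. Then every $T_m$ maps $L^{4/3}\times L^{4/3}\times L^2\times L^2$ into $L^{2/5,\infty}$, and some $T_m$ does not map it into $L^{2/5}$. Here $\alpha=(\frac14,\frac14,\frac12,\frac12,\frac12)$, and the tight sets are $\{1,2,3\}$ and $\{1,\dots,5\}$. The larger one brings no new input below $L^2$. This is the situation that requires the windows of Section \ref{sec:weak}.
\end{example}

\section{Model form}

Dyadic intervals are half-open and belong to the standard grid. For an interval $I$ with center $c(I)$, set
\[
\chi_I(x):=\Big(1+\frac{|x-c(I)|^2}{|I|^2}\Big)^{-5n},\qquad
\langle f\rangle_{s,I}:=\Big(\frac1{|I|}\int|f|^s\chi_I\Big)^{1/s}\lesssim\inf_IM_sf .
\]
The functions $f$, $f_j$, $g$ in Sections 3--6 are bounded.

\begin{definition}
A \emph{tile} is a dyadic rectangle $R=I_R\times\omega_R$ of area one, and $\xi_R$ is the left endpoint of $\omega_R$. A \emph{wave packet} for $R$ is a function $\phi$ with $|\phi|\le|I_R|^{-1}\chi_{I_R}^2$ whose spectrum lies within $2n|\omega_R|$ of $\xi_R$. We set $f[R]:=\sup_\phi|\langle f,\phi\rangle|$, the supremum being over these wave packets.
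\end{definition}

Since $1/\chi_{I_0}$ is a polynomial, dividing by $\chi_{I_0}$ does not enlarge the spectrum. If $I_R\subset I_0$, we can therefore localize by writing
\begin{equation}\label{eq:localize}
\langle f,\phi\rangle=\langle f\chi_{I_0},\tilde\phi\rangle,\qquad \tilde\phi:=\phi/\chi_{I_0},\qquad|\tilde\phi|\lesssim|I_R|^{-1}\chi_{I_R}.
\end{equation}

\begin{definition}
Let $C_0=8n^3$. A \emph{multitile} $P$ consists of a dyadic interval $I_P$ and a point $\xi_P\in\Gamma\cap|I_P|^{-1}\Z^n$ such that
\begin{equation}\label{eq:whitney}
C_0\le|I_P|\dist(\xi_P,\Gamma')\le10C_0 .
\end{equation}
Its $j$-th tile $P_j$ has space interval $I_P$, and $\xi_{P_j}$ is the $j$-th coordinate of $\xi_P$.
\end{definition}

All collections of tiles or multitiles are finite. For such a collection $\bP$, we write $\cI(\bP)$ for the set of its space intervals and $U(\bP)$ for their union. We write $\bP(I)$ for the elements whose space interval lies in $I$, and $\bP_j:=\{P_j:P\in\bP\}$. Given functions $F_j:\bP_j\to[0,\infty)$, the model form is
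\[
\Lambda(\bP):=\sum_{P\in\bP}|I_P|\prod_{j=1}^nF_j(P_j).
\]
We always discard the multitiles that contribute zero. Unless stated otherwise, $F_j=f_j[\,\cdot\,]$.

\begin{lemma}\label{lem:model}
For Schwartz functions $f_1,\dots,f_{n-1}$ we have $T_m(f_1,\dots,f_{n-1})=\sum_P\Pi_P$, with pointwise absolute convergence, where
$|\int\Pi_Pf_n|\lesssim|I_P|\prod_{j=1}^nf_j[P_j]$ for every bounded $f_n$.
\end{lemma}

\begin{proof}
Take smooth partitions of unity $\sum_s\psi(2^st)=1$ on $(0,\infty)$ and $\sum_l\eta(t-l)=1$ on $\R$, with $\psi$ supported in $[2C_0,8C_0]$ and $\eta$ in $[-1,1]$. Take also a Schwartz function $\vartheta$ with spectrum in $[-1,1]$ and $\sum_l\vartheta(x-l)=1$. Put
\begin{align*}
m_P(\xi)&:=m(\xi)\,\psi\big(|I_P|\dist(\xi,\Gamma')\big)\prod_{j<n}\eta\big(|I_P|(\xi_j-\xi_{P_j})\big),\\
\Pi_P(x)&:=\vartheta\Big(\frac{x-c(I_P)}{|I_P|}\Big)\,T_{m_P}(f_1,\dots,f_{n-1})(x).
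\end{align*}
Lattice points violating \eqref{eq:whitney} would give $m_P=0$. So the $\Pi_P$ add up to $T_m(f_1,\dots,f_{n-1})$, and $\sum_P|\Pi_P|\lesssim\prod_j\|\hat f_j\|_1$.

Let $\Delta_R$ have symbol $\tilde\eta(|I_R|(\xi-\xi_R))$, where $\tilde\eta$ is smooth, equals $1$ on $[-n,n]$ and vanishes outside $[-2n,2n]$. Then $|\Delta_Rf|\lesssim\chi_{I_R}^{-2}f[R]$. The spectrum of $\Pi_P$ lies within $n/|I_P|$ of $-\xi_{P_n}$. Thus $\int\Pi_Pf_n$ does not change if each $f_j$, $j\le n$, is replaced by $\Delta_{P_j}f_j$. By \eqref{eq:mikhlin}, the kernel of $T_{m_P}$ is an $L^1$-normalized bump at scale $|I_P|$ with decay of any prescribed order. The bound follows from this and the decay of $\vartheta$.
\end{proof}

By Fatou's lemma, it is enough to bound the finite sums $\Pi_\bP:=\sum_{P\in\bP}\Pi_P$ uniformly in $\bP$.

\section{Trees, size, mass}

\begin{definition}
A \emph{top} is a pair $T=(I_T,\xi_T)$ of a dyadic interval and a real number. A tile $R$ with $I_R\subset I_T$ is
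\begin{itemize}
\item \emph{overlapping} for $T$ if $-4n\le|I_R|(\xi_T-\xi_R)<4n$;
\item \emph{lacunary} for $T$ if $8n\le|I_R||\xi_T-\xi_R|\le C_1$.
\end{itemize}
The large constant $C_1$ depends only on $\Gamma'$ and is fixed in \eqref{eq:C1}. A \emph{forest} $\cF$ is a finite family of tops. Its counting function is $N_\cF:=\sum_T\one_{I_T}$, and its length is $|\cF|:=\sum_T|I_T|$. It \emph{covers} a collection $\bS$ of tiles if each tile of $\bS$ is overlapping for one of its tops. Given $F:\bS\to[0,\infty)$, we set
\[
\mass(\bS):=\sum_{R\in\bS}|I_R|F(R)^2,\qquad
\size(\bS)^2:=\sup_T\frac{\mass\{R\in\bS:R\text{ lacunary for }T\}}{|I_T|}.
\]
\end{definition}

We will repeatedly remove exceptional sets by means of the following standard lemma.

\begin{lemma}\label{lem:stop}
Let $\cI$ be a finite set of dyadic intervals.
\begin{enumerate}
\item[(i)] Let $c_I\ge0$ for $I\in\cI$. Suppose that each $I_0\in\cI$ contains a set $E$ with $|E|\le|I_0|/2$ and $\sum_{I\subset I_0,\,I\not\subset E}c_I\le a|I_0|$. Then $\sum_Ic_I\le2a\,|\bigcup_{I\in\cI}I|$.
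\item[(ii)] If no interval of $\cI$ is contained in $E$, then for each $x\in\bigcup_{I\in\cI}I$ there is $y\notin E$ that lies in all intervals of $\cI$ containing $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $|I_0|$ we get $\sum_{I\subset I_0}c_I\le a|I_0|+2a|E|\le2a|I_0|$. Summing over the maximal $I_0$ gives (i). For (ii), choose $y$ in the smallest interval containing $x$.
\end{proof}

In particular, suppose that $N_\cF\le N$ outside $E$. After the tops with $I_T\subset E$ are deleted, $N_\cF\le N$ everywhere.

The next two lemmas are variants of the size and energy estimates of \cite{LT,MTT}. The proofs follow the classical ones. We include them because we need the mass bound in Lemma \ref{lem:energy} without a logarithmic loss.

\begin{lemma}\label{lem:size}
For $F=f[\,\cdot\,]$ we have $\sup_\bS F+\size(\bS)\lesssim\sup_{I\in\cI(\bS)}\langle f\rangle_{1,I}$.
\end{lemma}

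\begin{proof}
Let the right side be $1$. The bound for $F$ is clear. For the size, we may assume that all tiles are lacunary for one top $T$, so that there are $O(1)$ tiles per space interval. Fix $I_0\in\cI(\bS)$, choose almost extremal wave packets $\phi_R$, and apply \eqref{eq:localize}. The functions $e^{-2\pi i\xi_Tx}\tilde\phi_R(x)$ have mean zero. By their spectral support, their derivatives are $O(|I_R|^{-2}\chi_{I_R})$. The discrete Littlewood--Paley square function built from such a family is of weak type $(1,1)$; see \cite[Chapter 2]{MS}. Hence $\sum_{R\in\bS(I_0)}F(R)^2\one_{I_R}\le C$ outside a set of measure at most $|I_0|/2$. Now apply both parts of Lemma \ref{lem:stop}.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\bS=\bS(I_0)$, $F=g[\,\cdot\,]$, $t>0$ and $e^2=\langle g\rangle_{2,I_0}^2|I_0|$. There are a forest $\cF$ with $|\cF|\lesssim e^2/t^2$ and a partition $\bS=\bS^1\cup\bS^2\cup\bS^3$ such that:
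\begin{itemize}
\item $\cF$ covers $\bS^1$;
\item each tile of $\bS^2$ is lacunary for a top of $\cF$, and $\mass(\bS^2)\lesssim e^2$;
\item $\size(\bS^3)\le t$, and $F\le t$ on $\bS^2\cup\bS^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Split $\bS$ into $O(1)$ parts and decrease $t$ by a constant factor. It is then enough to obtain $\size(\bS^3)\le2t$ under two separation assumptions: distinct lengths differ by a factor of at least $100C_1$, and distinct frequency intervals of equal length $|\omega|$ are at least $100C_1|\omega|$ apart.

\emph{A Bessel inequality.} Let $\bS'\subset\bS$ satisfy $F\le t'$. Suppose that each $R\in\bS'$ is overlapping or lacunary for a top $T(R)$ of a forest $\cF'$, and that for $R,R'\in\bS'$,
\begin{equation}\label{eq:SD}
|I_{R'}|<|I_R|\ \text{ and }\ |\xi_R-\xi_{R'}|\le3n|\omega_{R'}|\quad\Longrightarrow\quad I_{R'}\cap I_{T(R)}=\emptyset .
\end{equation}
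We claim that
\begin{equation}\label{eq:bessel}
\mass(\bS')\lesssim e^2+e\,t'|\cF'|^{1/2}.
\end{equation}
Choose wave packets such that $a_R=\langle g,\phi_R\rangle$ has modulus at least $F(R)/2$. By \eqref{eq:localize}, we have $\mass(\bS')\lesssim e\,\|\sum_R|I_R|a_R\tilde\phi_R\|_2$. Expand the square of this norm. By Schur's test, pairs of equal length contribute $O(\mass(\bS'))$. A pair with $|I_{R'}|<|I_R|$ contributes $O(t'^2\int_{I_{R'}}\chi_{I_R})$, and it contributes only if the two spectra meet. For fixed $R$, the intervals $I_{R'}$ of such tiles avoid $I_{T(R)}$ by \eqref{eq:SD}. They are also pairwise disjoint: two such tiles of equal length have the same frequency interval, and \eqref{eq:SD} applies to two of different lengths. So these pairs contribute at most
\[
Ct'^2\sum_{T\in\cF'}\ \sum_{I\subset I_T}\int_{\R\setminus I_T}\chi_I\lesssim t'^2|\cF'|.
\]
This proves \eqref{eq:bessel}.

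\emph{Large coefficients.} For $l\ge0$, consider the tiles with $2^lt<F\le2^{l+1}t$. Select one with $|I_R|$ maximal, create the top $(I_R,\xi_R)$, move the tiles overlapping for it to $\bS^1$, and repeat. The selected tiles satisfy \eqref{eq:SD}. By \eqref{eq:bessel}, the tops have total length $O(4^{-l}e^2/t^2)$, which we sum over $l$. All remaining tiles have $F\le t$.

\emph{Large trees.} Call a lacunary tile for $T$ \emph{upper} if $\xi_R>\xi_T$. Among the tops with $I_T\subset I_0$ whose remaining upper tiles have mass at least $t^2|I_T|$, select one with $\xi_T$ maximal. Move these upper tiles to $\bS^2$, setting $T(R)=T$ for them, and move the tiles overlapping for $T$ to $\bS^1$. Repeat as long as possible, and call the resulting forest $\cF'$.

Let $R,R'\in\bS^2$ satisfy the hypothesis of \eqref{eq:SD}. Then $|\xi_{T(R)}-\xi_{R'}|<4n|\omega_{R'}|$, so $\xi_{T(R)}>\xi_{T(R')}$ and $T(R)$ was selected first. Since $R'$ was not removed at that time, \eqref{eq:SD} holds. As $t^2|\cF'|\le\mass(\bS^2)$, inequality \eqref{eq:bessel} gives $t^2|\cF'|\le\mass(\bS^2)\lesssim e^2$. Finally, run the symmetric selection for the lower tiles, and let $\bS^3$ be what is left.
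\end{proof}

We will apply such partitions to coefficients that are not controlled by averages of a function, so we give them a name.

\begin{definition}
A \emph{$(t,N)$-splitting} of $\bS$ over a dyadic interval $J$ is a partition $\bS(J)=\bS^1\cup\bS^2\cup\bS^3$ such that $\bS^1$ is covered by a forest of length $O(N|J|)$ and
\[
\mass(\bS^2)\lesssim t^2N|J|,\qquad\size(\bS^3)\le t,\qquad F\le t\ \text{ on }\bS^2\cup\bS^3 .
\]
We say that $F$ is of \emph{type $(\gamma,a)$} on $\bS$ if $F\le a$ and $\bS$ has an $(aN^{-\gamma},N)$-splitting over $J$ for every $N\ge1$ and every $J$.
\end{definition}

Both notions pass to subcollections. Replacing $I_T$ by $I_T\cap J$, we always take the tops inside $J$.

\begin{lemma}\label{lem:type}
Let $1<s\le2$ and $\langle f\rangle_{s,I}\le a$ for all $I\in\cI(\bS)$. Then $f[\,\cdot\,]$ is of type $(1/s',Ca)$ on $\bS$.
\end{lemma}

\begin{proof}
Let $a=1$ and $t=N^{-1/s'}$. Treating the maximal intervals of $\cI(\bS(J))$ separately, we may assume that $J\in\cI(\bS)$. Put $g=f\one_{\{|f|^s\le N\}}$. Then $\langle g\rangle_{2,J}^2\le t^2N$, and $\langle f-g\rangle_{1,I}\le t$ for all $I\in\cI(\bS)$. Take the partition that Lemma \ref{lem:energy} gives for $g$. By Lemma \ref{lem:size}, the coefficients and the size of $f-g$ are $O(t)$. In particular, the mass of $f-g$ on $\bS^2$ is $O(t^2|\cF|)=O(t^2N|J|)$. Conclude with $f[R]\le g[R]+(f-g)[R]$.
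\end{proof}

A splitting controls the lacunary tiles of any other forest.

\begin{lemma}\label{lem:lac}
Suppose that $\bS$ has a $(t,N)$-splitting over $J$, and let $\cF'$ be a forest. The tiles of $\bS(J)$ that have $F\le t$ and are lacunary for some top of $\cF'$ have mass $O\big(t^2(N|J|+|\cF'|)\big)$.
\end{lemma}

\begin{proof}
This is immediate for the tiles in $\bS^2\cup\bS^3$. Let $\cF$ be the forest covering $\bS^1$. Fix $x$, and let $X=\{\xi_T:T\in\cF\cup\cF',\ x\in I_T\}$. We show that $O(\#X)$ of the tiles in question belong to $\bS^1$ and have $x\in I_R$. Integration in $x$ then gives the lemma.

For $\rho\in2^\Z$ choose maximal $\rho$-separated sets $X_\rho\subset X$ with $X_{2\rho}\subset X_\rho$. Let $C>4C_1$ be a power of two. For a tile $R$ as above with $|\omega_R|=\rho$, the set $X$ has two points within $C_1\rho$ of $\xi_R$ that are at least $4n\rho$ apart. Hence $X_\rho$ has two points within $2C_1\rho$ of $\xi_R$, and one of them is not in $X_{C\rho}$. Charge $R$ to that point. A point lies in $X_\rho\setminus X_{C\rho}$ for $O(1)$ values of $\rho$, so it is charged $O(1)$ times.
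\end{proof}

\section{Strong type bounds in the open range}

As in \cite{BM,V}, we prove a localized estimate and deduce the global bounds from it.

\subsection{A localized estimate}

\begin{proposition}\label{prop:basic}
Let $\gamma\in(0,1]^n$ dominate $\Gamma'$ strictly. If each $F_j$ is an arbitrary function of type $(\gamma_j,a_j)$ on $\bP_j$, then $\Lambda(\bP)\lesssim|U(\bP)|\prod_ja_j$.
\end{proposition}

\begin{proof}
Let all $a_j=1$, and choose $\delta>0$ so that $\gamma/(1+2\delta)$ dominates $\Gamma'$. Fix $I_0\in\cI(\bP)$ and restrict to $\bP(I_0)$. Give a tile of $\bP_j$ the level $l\ge0$ if $2^{-(l+1)\gamma_j}<F_j\le2^{-l\gamma_j}$ there. The tiles of level $l$ are covered by a forest $\cF_{j,l}$ of length $O(2^l|I_0|)$. Outside a set $E\subset I_0$ with $|E|\le|I_0|/2$ we therefore have
\begin{equation}\label{eq:count}
N_{\cF_{j,l}}\le C2^{(1+\delta)l}\qquad\text{for all }j,l.
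\end{equation}
Delete the multitiles and tops whose interval lies in $E$. By Lemma \ref{lem:stop}, \eqref{eq:count} now holds everywhere, and it suffices to bound the remaining sum by $C|I_0|$.

Let $P$ have levels $l_1,\dots,l_n$, and choose a good direction $B$ of $\Gamma'$ adapted to them. For $i\in B$, choose $T_i\in\cF_{i,l_i}$ for which $P_i$ is overlapping. Let $v\in\Gamma'$ be the point with $v_i=\xi_{T_i}$ for $i\in B$. Comparing $v$ with the point of $\Gamma'$ nearest to $\xi_P$, we get from \eqref{eq:whitney}
\begin{equation}\label{eq:C1}
C_0\le|I_P||\xi_P-v|\le C_1 ,
\end{equation}
with $C_1$ depending only on $\Gamma'$. The coordinates of $\xi_P-v$ add up to zero, so two of them have modulus at least $8n/|I_P|$. Thus there are two indices $j_1,j_2\notin B$ for which $P_j$ is lacunary for every top $(I,v_j)$ with $I\supset I_P$.

Let $\bQ$ be the set of multitiles with given $B$, $(l_i)_{i\in B}$, $j_1$ and $j_2$. With the coefficients of \eqref{eq:coeff}, put $u_j=\max\{l_i:i\in B,\ c_{ji}\ne0\}$, or $u_j=0$ if there is no such $i$. Then $u_i=l_i$ on $B$, the direction $B$ is adapted to $u$, and $F_j\le2^{-\gamma_ju_j}$ on $\bQ_j$ for all $j$. We claim that for $j\in\{j_1,j_2\}$,
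\begin{equation}\label{eq:claim}
\sum_{P\in\bQ}|I_P|F_j(P_j)^2\lesssim2^{-2\gamma_ju_j}\,2^{(1+\delta)u(B)}|I_0| .
\end{equation}

Suppose first that there is $i\in B$ with $c_{ji}\ne0$ and $l_i=u_j$. Fix the tops $T_{i'}$ for $i'\in B\setminus\{i\}$, and let $J$ be the intersection of $I_0$ with their intervals. Since $(B\setminus\{i\})\cup\{j\}$ is a good direction, $P_j$ now determines $P$ up to $O(1)$ choices. As $T_i$ varies, the tops $(I_{T_i}\cap J,v_j)$ form a forest of length $O(2^{(1+\delta)l_i}|J|)$, by \eqref{eq:count}. Each $P_j$ is lacunary for one of them. By Lemma \ref{lem:lac} with $N=2^{l_i}$, these multitiles contribute $O(2^{-2\gamma_ju_j}2^{(1+\delta)l_i}|J|)$. Summing $|J|$ over the fixed tops with \eqref{eq:count} gives \eqref{eq:claim}. If all $c_{ji}$ vanish, then $v_j=0$. In that case fix all the tops, and argue in the same way with the single top $(J,0)$ and $N=1$.

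By \eqref{eq:claim}, the Cauchy--Schwarz inequality and Lemma \ref{lem:greedy}(i),
\[
\Lambda(\bQ)\lesssim2^{(1+\delta)u(B)-\gamma\cdot u}|I_0|\le2^{-\delta u(B)}|I_0| .
\]
This is summable over $(l_i)_{i\in B}$.
\end{proof}

\begin{corollary}\label{cor:max}
Let $\gamma$ dominate $\Gamma'$ strictly and let $D\subset[n]$. For $j\in D$, suppose that $F_j=f_j[\,\cdot\,]$ and $\gamma_j=1/q_j'\le1/2$. For $j\notin D$, suppose that $F_j$ is of type $(\gamma_j,a_j)$ on $\bP_j$. Then
\[
\Lambda(\bP)\lesssim\prod_{j\notin D}a_j\int_{U(\bP)}\ \prod_{j\in D}\ \sup_{I\in\cI(\bP),\,I\ni x}\langle f_j\rangle_{q_j,I}\,dx .
\]
\end{corollary}

\begin{proof}
Split $\bP$ according to the dyadic sizes of the averages $\langle f_j\rangle_{q_j,I_P}$, $j\in D$. Apply Lemma \ref{lem:type} and Proposition \ref{prop:basic} to each part, and sum the resulting geometric series at each point $x$.
\end{proof}

\subsection{Passing to global bounds}

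\begin{lemma}\label{lem:global}
Let $p\le1$ and fix $f_1,\dots,f_{n-1}$. Let $\Phi$ be measurable, with $0<\inf_I\Phi<\infty$ for every dyadic $I$. Suppose that
\begin{equation}\label{eq:local}
\Lambda(\bP)\lesssim\lambda^{1/p}\,|U(\bP)|\sup_{I\in\cI(\bP)}\langle f_n\rangle_{2,I}
\end{equation}
for all $\lambda>0$, all $f_n$, and all $\bP$ such that $\inf_I\Phi\le\lambda$ for every $I\in\cI(\bP)$. Then every $\bP$ satisfies $\|\Pi_\bP\|_p^p\lesssim\|\Phi\|_1$. If $p<1$, it also satisfies $\|\Pi_\bP\|_{p,\infty}^p\lesssim\|\Phi\|_{1,\infty}$.
\end{lemma}

\begin{proof}
Let $\bP^l=\{P\in\bP:2^l<\inf_{I_P}\Phi\le2^{l+1}\}$, and let $I_0$ be maximal in $\cI(\bP^l)$. For $\nu\in\Z$, test against functions $f_n$ bounded by $1$ and supported in $I_0+\nu|I_0|$. Lemma \ref{lem:model} and \eqref{eq:local} give
\[
\|\Pi_{\bP^l(I_0)}\|_{L^1(I_0+\nu|I_0|)}\lesssim2^{l/p}(1+|\nu|)^{-4n}|I_0| .
\]
Apply H\"older's inequality on each translate, and sum over $\nu$ and $I_0$. We obtain
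\[
\|\Pi_{\bP^l}\|_r^r\lesssim2^{lr/p}\,|\{\Phi>2^l\}|\qquad(1/n\le r\le1).
\]
Note that $p>1/n$. The strong bound follows by taking $r=p$ and summing over $l$. For the weak bound at height $2^{l_0/p}$, use Chebyshev's inequality with $r=1$ for the sum over $l\le l_0$, and with $r=1/n$ for the sum over $l>l_0$. Both give $O(2^{-l_0}\|\Phi\|_{1,\infty})$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{th:main}(a)]
For small $\varepsilon>0$, the vector $\gamma_j=\alpha_j-\varepsilon$ dominates $\Gamma'$ strictly. Define $q_j$ by $1/q_j'=\gamma_j$. Then $1<q_j<2$ and $1/q_j>1/p_j$. If $p>1$, Corollary \ref{cor:max} with $D=[n]$ gives
$\Lambda(\bP)\lesssim\int\prod_jM_{q_j}f_j\lesssim\prod_{j\le n}\|f_j\|_{p_j}$,
and we conclude by duality. If $p\le1$, normalize $\|f_j\|_{p_j}=1$ for $j<n$. The same corollary gives \eqref{eq:local} for $\Phi=\sum_{j<n,\,p_j<\infty}(M_{q_j}f_j)^{p_j}$, and $\|\Phi\|_1\lesssim1$.
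\end{proof}

\section{Weak type bounds on the boundary}\label{sec:weak}

In this section \eqref{eq:weak} holds and \eqref{eq:strong} fails. We use the sets $S_1,\dots,S_b$, $S_*$ and $D$ of Lemma \ref{lem:tight}, and we put
\[
A:=\{j\in S_*:\alpha_j<1/2\},\qquad s_j:=1/(1-\alpha_j).
\]
Thus $p\le2/3$, $s_n=2$, and $s_j=\min(p_j,2)$ for $j<n$. Each $S_i$ contains at least two elements of $A$. Given one index $j_i\in S_i$ for each $i=1,\dots,b$, define
\begin{equation}\label{eq:gamma}
\gamma_{j_i}=1,\qquad\gamma_j=\alpha_j-\varepsilon\quad\text{for all other }j .
\end{equation}
Every tight set contains some $S_i$. Hence $\gamma$ is positive and dominates $\Gamma'$ strictly if $\varepsilon>0$ is small. We fix an $\varepsilon$ that works for all choices of the $j_i$ and satisfies $\alpha_j+\varepsilon\le1/2$ on $A$. We set $\delta=\varepsilon/4$.

\subsection{Frequency windows}

\begin{definition}
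Let $\bS=\bS(I_0)$ and $0<F\le\lambda$ on $\bS$. We call $\bS$ a \emph{$(\lambda,N)$-block of the first kind} if it is covered by a forest with $N_\cF\le N$. We call it a \emph{$(\lambda,N)$-block of the second kind} if $\sum_RF(R)^2\one_{I_R}\le\lambda^2N$.
\end{definition}

The next lemma divides a block into about $N/K$ pieces, in such a way that any frequency window sees about $K$ trees at most.

\begin{lemma}\label{lem:window}
Let $\bS$ be a $(\lambda,N)$-block and let $K\in[1,N]$ be a power of two. If $K>1$, assume that $\size(\bS)\le\lambda$. Let $0<\gamma\le1$, with $\gamma\le1/2$ if the block is of the second kind. Then one can attach to each $R\in\bS$ a dyadic interval $\omega_R^*$ of length $|\omega_R|$ within $4n|\omega_R|$ of $\omega_R$, and a dyadic rectangle $J_R\times W_R\supset I_R\times\omega_R^*$, with the following properties.
\begin{enumerate}
\item[(i)] The distinct rectangles $J\times W$ that occur satisfy $\sum|J|\lesssim(N/K)|I_0|$.
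\item[(ii)] For each dyadic $W$, the collection $\bS_W:=\{R\in\bS:\omega_R^*\subset W\subset W_R\}$ splits into parts $\bS_{W,L}$, where $L\in2^\Z$ and $L\le K$. On $\bS_{W,L}$ the function $F$ is of type $(\gamma,a(L))$, where
\[
a(L)=3\lambda L^\gamma\ \text{ if }L\ge1,\qquad a(L)=3\lambda L^{1/2}\ \text{ if }L<1 .
\]
For a block of the first kind, only $L\ge1$ occurs.
\item[(iii)] For all $\rho$ and $L$, we have $\sum_{|W|=\rho}\one_{U(\bS_{W,L})}\lesssim N/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: weighted tops.} For the first kind, choose a top for which $R$ is overlapping, and let $\omega_R^*$ be the dyadic interval of length $|\omega_R|$ containing its frequency. For the second kind, let $\omega_R^*=\omega_R$. Treating the two half-lines separately, we may assume that all $\omega_R^*$ lie in one dyadic interval $W_0$.

For the second kind, give each $R$ its own top $T=T(R)=(I_R,\xi_R)$, and put $w_T=F(R)^2/\lambda^2$ and $W_T=\omega_R$.

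For the first kind, take the tops inside $I_0$ and order them by nonincreasing $|I_T|$. Let $T(R)$ be the first top with $I_T\supset I_R$ and $\xi_T\in\omega_R^*$. The tile $R$ is overlapping for it. Discard the tops that are not of the form $T(R)$, and put $w_T=1$. Let $W_T$ be the largest dyadic subinterval of $W_0$ that contains $\xi_T$ and contains no $\xi_{T'}$ with $T'$ earlier than $T$ and $I_{T'}\supset I_T$.

In both cases $w_T\le1$, $\sum_Tw_T\one_{I_T}\le N$, and $\xi_{T(R)}\in\omega_R^*\subset W_{T(R)}$. Moreover, for each dyadic $W$,
\begin{equation}\label{eq:disjoint}
\text{the tops $T(R)$ with $\omega_R^*\subset W\subset W_{T(R)}$ have pairwise disjoint intervals.}
\end{equation}
For the first kind this follows from the definition of $W_T$. For the second kind, these tiles all have frequency interval $W$.

\emph{Step 2: a first family of rectangles.} Go through the dyadic intervals $W\subset W_0$ that contain some $W_T$, in order of increasing length. At $W$, consider the unmarked tops with $W_T\subset W$. Take the maximal dyadic $J\subset I_0$ for which these tops satisfy $\sum_{I_T\subset J}w_T|I_T|>K|J|$. Put each such $J\times W$ in a family $\mathcal C_1$, and mark the tops that appear in its sum. Each top is marked at most once, so $\sum_{\mathcal C_1}|J|\le(N/K)|I_0|$. Once $W$ has been treated, the unmarked tops with $W_T\subset W$ satisfy
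\begin{equation}\label{eq:carleson}
\sum_{I_T\subset J}w_T|I_T|\le K|J|\qquad\text{for all dyadic }J\subset I_0 .
\end{equation}

\emph{Step 3: a second family.} Start with $\mathcal C_2=\{I_0\times W_0\}$. For the second kind, do nothing more. For the first kind we use the usual separator argument for binary trees, going through the tops in their order. At $T$, consider the tops $T'$ up to and including $T$ with $I_{T'}\supset I_T$. Their intervals $W_{T'}$ are distinct, by \eqref{eq:disjoint}. Group them according to the smallest $W\supset W_{T'}$ such that $J\times W\in\mathcal C_2$ for some $J\supset I_T$.

If the group of $T$ has reached $3K+1$ members, choose a minimal dyadic $W$ that contains $W_{T'}$ for at least $K$ members of this group, and add $I_T\times W$ to $\mathcal C_2$. By minimality, $W$ contains at most $2K-1$ of these intervals. So the group is divided into two groups with between $K$ and $3K$ members, and the other groups do not change.

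Consequently, after each step all groups have at most $3K$ members, and they all have at least $K$ members unless there is only one group. Hence at most $N/K$ rectangles of $\mathcal C_2$ lie above any point, and $\sum_{\mathcal C_2}|J|\le(N/K)|I_0|$.

Let $J_R\times W_R$ be a rectangle of $\mathcal C_1\cup\mathcal C_2$ that contains $I_R\times\omega_R^*$, with $|W_R|$ as small as possible. Then (i) holds.

\emph{Step 4: packing in a window.} We claim that for all dyadic $W$ and $J$,
\begin{equation}\label{eq:packing}
\sum_{T\in\{T(R)\,:\,R\in\bS_W(J)\}}w_T|I_T\cap J|\le6K|J| .
\end{equation}
We may assume that $J\subset I_0$. There are three sorts of tops $T=T(R)$ in this sum.
\begin{itemize}
\item Those with $W\subset W_T$ contribute at most $|J|$, by \eqref{eq:disjoint}.
\item Suppose that $W_T\subsetneq W$ and $I_T\subset J$. If $T$ had been marked at an interval strictly inside $W$, the corresponding rectangle would contain $I_R\times\omega_R^*$, contrary to $W\subset W_R$. By \eqref{eq:carleson} for the two halves of $W$, these tops contribute at most $2K|J|$.
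\item Suppose that $W_T\subsetneq W$ and $I_T\supsetneq J$, which happens only for the first kind. For the same reason, no $J'\times W'\in\mathcal C_2$ has $J'\supset J$ and $W_T\subset W'\subsetneq W$. So these tops lie in a single group once the last top with interval containing $J$ has been treated. They contribute at most $3K|J|$.
\end{itemize}

\emph{Step 5: the parts $\bS_{W,L}$.} Let $\cF_W=\{T(R):R\in\bS_W\}$. For $R\in\bS_W$, let $\mu(R)$ be the total weight of the tops of $\cF_W$ with $I_T\supset I_R$. Put $R$ in $\bS_{W,L}$ if $L$ is the largest element of $2^\Z$ not exceeding $\min(\mu(R),K)$. For the first kind, $L\ge1$. The families $\cF_W$ with $|W|=\rho$ are disjoint, and $\sum_{T\in\cF_W}w_T\one_{I_T}\ge L$ on $U(\bS_{W,L})$. This gives (iii).

Next, \eqref{eq:packing} holds for $\bS_{W,L}$ with $6L$ in place of $6K$. Indeed, if $L<K$, the tops $T(R)$ with $R\in\bS_{W,L}$ have total weight less than $2L$ above any point, as one sees by considering the shortest of them. For the first kind, it follows that $\bS_{W,L}(J)$ is covered by a forest of length at most $6L|J|$. For the second kind, it follows that $\mass(\bS_{W,L}(J))\le6\lambda^2L|J|$, and in particular that $F^2\le6\lambda^2L$. In all cases $F\le a(L)$.

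Finally, let $N'\ge1$ and $t=a(L)N'^{-\gamma}$. We need a $(t,N')$-splitting over $J$. If $N'<L$, then $K>1$ and $t\ge\lambda$, so everything can go to $\bS^3$. Let $N'\ge L$. For the first kind, everything goes to $\bS^1$. For the second kind we have $\lambda^2L\le t^2N'$, because $\gamma\le1/2$. The tiles with $F>t$ go to $\bS^1$; their own tops have total length at most $6N'|J|$. The other tiles go to $\bS^2$.
\end{proof}

For the indices in $D$ we cut the functions themselves into windows. Fix a Schwartz function $\psi$ with $\hat\psi=1$ on $[-3n,3n]$. For $\rho\in2^\Z$ and $\nu\in\Z$, put
\[
W^\nu=[\nu\rho,(\nu+1)\rho),\qquad f_\nu(x)=\int f(x-y/\rho)\,\psi(y)\,e^{2\pi i\nu y}\,dy .
\]
Then $f[R]=f_\nu[R]$ whenever $\omega_R\subset W^\nu$.

\begin{lemma}\label{lem:HY}
Let $1<q<s\le2$, and let $I_1$ be dyadic with $\rho|I_1|\ge1$. The function
\[
G(x):=\Big(\sum_\nu\ \sup_{x\in I\subset I_1}\langle f_\nu\rangle_{q,I}^{s'}\Big)^{1/s'}
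\]
satisfies $\int_{I_1}G^s\lesssim\langle f\rangle_{s,I_1}^s|I_1|$.
\end{lemma}

\begin{proof}
Let $H(x)=\|(f_\nu(x))_\nu\|_{\ell^{s'}}$. The Hausdorff--Young inequality, applied on each unit interval in $y$, gives
$H(x)^s\lesssim\int|f(x-y/\rho)|^s(1+|y|)^{-20n}\,dy$.
Since $\rho|I_1|\ge1$, it follows that $\langle H\rangle_{s,I_1}\lesssim\langle f\rangle_{s,I_1}$. For $x\in I\subset I_1$ we have $|I|^{-1}\chi_I\lesssim|I_1|^{-1}\chi_{I_1}$ outside $3I_1$. Hence
\[
\langle f_\nu\rangle_{q,I}\lesssim M_q(f_\nu\one_{3I_1})(x)+\langle f_\nu\rangle_{s,I_1}.
\]
Use the Fefferman--Stein inequality in $L^{s/q}(\ell^{s'/q})$ for the first term. For the second, use Minkowski's inequality, which applies because $s'\ge s$.
\end{proof}

\subsection{A localized endpoint estimate}

In this subsection the $F_j$ with $j\in S_*$ are arbitrary. For $j\in D$ we assume that
\begin{equation}\label{eq:D}
F_j=f_j[\,\cdot\,],\qquad\langle f_j\rangle_{s_j,I}\le1\quad\text{for all }I\in\cI(\bP).
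\end{equation}

\begin{proposition}\label{prop:block}
Let $\bP=\bP(I_0)$ and $N_1,\dots,N_b\ge1$. For $j\in S_i$, suppose that $\bP_j$ is a $(\lambda_j,K_jN_i)$-block, where $K_j\ge1$ is a power of two, and that $\size(\bP_j)\le\lambda_j$ if $K_j>1$. Suppose also that each $S_i$ contains an index $j_i$ for which the block is of the first kind and $K_{j_i}=1$. Then
\[
\Lambda(\bP)\lesssim|I_0|\prod_{i=1}^bN_i^{d(S_i)}\prod_{j\in S_*}\lambda_jK_j^{\alpha_j-\varepsilon}\log(2K_j).
\]
\end{proposition}

\begin{proof}
Define $\gamma$ by \eqref{eq:gamma}, and apply Lemma \ref{lem:window} to $\bP_j$, $K_j$ and $\gamma_j$ for each $j\in S_*$. Given $P$, choose $j_0\in S_*$ for which $\rho:=|W_{P_{j_0}}|$ is smallest. Then $\rho|I_P|\ge1$. Define $\nu\in\Z^n$ by $\omega_{P_j}^*\subset W^{\nu_j}$ for $j\in S_*$ and $\omega_{P_j}\subset W^{\nu_j}$ for $j\in D$. By \eqref{eq:whitney}, $\nu$ lies within $O(1)$ of $\Gamma'$. By the choice of $\rho$, for each $j\in S_*$ the tile $P_j$ belongs to $(\bP_j)_{W^{\nu_j},L_j}$ for some $L_j$.

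Let $\bQ$ be the set of multitiles with a given index $j_0\in S_{i_0}$, a given rectangle $J\times W=J_{P_{j_0}}\times W_{P_{j_0}}$, and given $(L_j)_{j\in S_*}$. Both $\rho$ and $\nu_{j_0}$ are constant on $\bQ$. We claim that
\begin{equation}\label{eq:class}
\Lambda(\bQ)\lesssim|J|\,Z\prod_{j\in S_*}a_j(L_j),\qquad
Z:=\frac1{N_{i_0}}\prod_iN_i^{d(S_i)}\prod_{j\in S_*}\Big(\frac{K_j}{L_j}\Big)^{\gamma_j}.
\end{equation}
This implies the proposition. Indeed, $\sum|J|\lesssim N_{i_0}|I_0|$ by Lemma \ref{lem:window}(i). For $j=j_i$ only $L_j=K_j=1$ occurs. For the other $j\in S_*$ we have $\gamma_j<1/2$, so
$\sum_{L\le K_j}a_j(L)(K_j/L)^{\gamma_j}\lesssim\lambda_jK_j^{\gamma_j}\log(2K_j)$.

To prove \eqref{eq:class} we use Lemma \ref{lem:stop}(i). Fix $I_1\in\cI(\bQ)$. For $j\in D$ define $q_j<s_j$ by $1/q_j'=\gamma_j$, and let $G_j$ be the function of Lemma \ref{lem:HY} for $f_j$, $q_j$, $s_j$. By \eqref{eq:D}, the set $E=\bigcup_{j\in D}\{x\in I_1:G_j(x)>C\}$ has measure at most $|I_1|/2$ if $C$ is large. Let $\bQ'=\{P\in\bQ(I_1):I_P\not\subset E\}$, and put
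\[
g_j(\nu_j,x)=\sup_{I\in\cI(\bQ'),\,I\ni x}\langle(f_j)_{\nu_j}\rangle_{q_j,I}.
\]
By Lemma \ref{lem:stop}(ii), $\|g_j(\cdot,x)\|_{\ell^{1/\alpha_j}}\le C$ for every $x\in U(\bQ')$. Split $\bQ'$ into parts $\bQ'_\nu$ according to $\nu$. Corollary \ref{cor:max} and Lemma \ref{lem:window}(ii) give
\begin{equation}\label{eq:inwindow}
\Lambda(\bQ'_\nu)\lesssim\prod_{j\in S_*}a_j(L_j)\int_{U(\bQ'_\nu)}\prod_{j\in D}g_j(\nu_j,x)\,dx .
\end{equation}

Fix $x$ and $(\nu_j)_{j\in D}$. We count the $\nu$ with $x\in U(\bQ'_\nu)$. Let $V=\Gamma'\cap\R^{S_*\setminus\{j_0\}}$. Choose a good direction $B$ of $V$ adapted to the vector $u$ with $u_j=\log_2(K_j/L_j)$ on $S_*$ and $u_j=0$ on $D$. A point of $\Gamma'$ is determined by its coordinates in $D\cup\{j_0\}\cup B$. So $(\nu_j)_{j\in B}$ determines $\nu$ up to $O(1)$ choices. By Lemma \ref{lem:window}(iii), the number of $\nu$ is therefore at most
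\[
C\prod_i\prod_{j\in B\cap S_i}\frac{K_jN_i}{L_j}=C\,2^{u(B)}\prod_iN_i^{\#(B\cap S_i)} .
\]
By Lemma \ref{lem:tight}(ii), $\#(B\cap S_i)=d(S_i\setminus\{j_0\})$. For $i=i_0$ this is at most $d(S_{i_0})-1$, because $d(S_{i_0}\setminus\{j_0\})<\alpha(S_{i_0})=d(S_{i_0})$. Also $u(B)\le\gamma\cdot u$ by Lemma \ref{lem:greedy}(i), since $\gamma$ dominates $V$. Hence the number of $\nu$ is $O(Z)$.

Finally, $(\nu_j)_{j\in D}$ lies within $O(1)$ of the projection of $\Gamma'$ to $\R^D$. By Lemmas \ref{lem:tight}(ii) and \ref{lem:greedy}(iii), the sum of $\prod_{j\in D}g_j(\nu_j,x)$ over these points is $O(1)$. Summing \eqref{eq:inwindow} over $\nu$, we obtain $\Lambda(\bQ')\lesssim|I_1|Z\prod_ja_j(L_j)$. Since $U(\bQ)\subset J$, this proves \eqref{eq:class}.
\end{proof}

Now we sum over the blocks. Only one series remains for each minimal tight set.

\begin{proposition}\label{prop:envelope}
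For $j\in S_*$ and integers $l\ge0$, let $\sigma_j(l)=c_j(l)2^{-\alpha_jl}$, where $c_j>0$ and $2^{-\delta}\le c_j(l+1)/c_j(l)\le2^\delta$. Suppose that $F_j\le\sigma_j(0)$, and that $\bP_j$ has a $(\sigma_j(l),2^l)$-splitting over every dyadic interval, for every $l$. Then
\[
\Lambda(\bP)\lesssim|U(\bP)|\prod_{i=1}^b\ \sum_{l\ge0}\ \prod_{j\in S_i}c_j(l).
\]
\end{proposition}

\begin{proof}
Each $\sigma_j$ decreases to zero. Give $P_j$ the level $l$ if $\sigma_j(l+1)<F_j(P_j)\le\sigma_j(l)$. Let $\ell_i$ be the smallest level among the $P_j$ with $j\in S_i$, and let it be attained at $j_i$. We may assume that all $\ell_i$ and $j_i$ are constant on $\bP$, provided that we prove
\begin{equation}\label{eq:fixed}
\Lambda(\bP)\lesssim|U(\bP)|\prod_i\prod_{j\in S_i}c_j(\ell_i).
\end{equation}
We use Lemma \ref{lem:stop} once more. Fix $I_0\in\cI(\bP)$ and restrict to $\bP(I_0)$.

Let $j\in S_i\setminus\{j_i\}$. For $R\in\bP_j$, let $\kappa\ge0$ be the least integer such that $R$ is not in the part $\bS^3$ of the splitting over $I_0$ with index $l=\ell_i+\kappa$. Sort the tiles according to $\kappa$, and according to whether they lie in $\bS^1$ or in $\bS^2$ for that splitting. For $j=j_i$, all tiles lie in the part $\bS^1$ with index $\ell_i+1$. They form one class, to which we give $\kappa=0$. For each class put
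\[
\lambda_j=2\sigma_j(\ell_i+\kappa),\qquad K_j=2^{\lceil(1+\delta)\kappa\rceil},\qquad N_i=C2^{\ell_i}.
\]
On the class we have $F_j\le\lambda_j$. If $\kappa\ge1$, its size is also at most $\lambda_j$.

For a class in $\bS^1$, consider the counting function of the covering forest. For a class in $\bS^2$, consider $\lambda_j^{-2}\sum_RF_j(R)^2\one_{I_R}$. In both cases the integral is $O(2^{\ell_i+\kappa}|I_0|)$. If $C$ is large, each of these functions is therefore at most the corresponding $K_jN_i$ outside one set $E\subset I_0$ with $|E|\le|I_0|/2$. Delete the multitiles and tops whose interval lies in $E$. Each class then becomes a $(\lambda_j,K_jN_i)$-block.

Apply Proposition \ref{prop:block} to each choice of classes. Since $d(S_i)=\alpha(S_i)$, the remaining multitiles contribute at most
\[
C|I_0|\prod_i\prod_{j\in S_i}c_j(\ell_i)\sum_{\kappa\ge0}(1+\kappa)\,2^{\kappa\left(\delta-\alpha_j+(1+\delta)(\alpha_j-\varepsilon)\right)} .
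\]
The series converge because $\delta=\varepsilon/4$. This proves \eqref{eq:fixed}.
\end{proof}

\subsection{Summing over heights}

For $h\in2^\Z$ write $f^h=f\one_{\{h/2<|f|\le h\}}$. Define
\[
M_j^*f:=\Big(\sum_h(M_{p_j}f^h)^2\Big)^{1/2}\quad(j\in A),\qquad M_j^*f:=M_{s_j}f\quad(j\notin A).
\]
For every $j<n$, the operator $M_j^*$ is of weak type $(p_j,p_j)$. For $j\in A$ this is the Fefferman--Stein inequality on $L^1(\ell^{2/p_j})$, applied to the disjointly supported functions $|f^h|^{p_j}$. Here we use that $p_j<2$.

\begin{proposition}\label{prop:endpoint}
Suppose that every $I\in\cI(\bP)$ satisfies $\inf_IM_j^*f_j\le1$ for $j\in A$ and $\langle f_j\rangle_{s_j,I}\le1$ for $j\notin A$. Then $\Lambda(\bP)\lesssim|U(\bP)|$.
\end{proposition}

\begin{proof}
For $j\in A$ we use $f_j[R]\le\sum_hf_j^h[R]$. For $u\in\Z$, consider the intervals $I\in\cI(\bP)$ with
\[
h2^{-u-1}<\langle f_j^h\rangle_{1,I}\le h2^{-u},
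\]
and let $U_{j,h,u}$ be their union. These intervals satisfy $\langle f_j^h\rangle_{s,I}\sim h2^{-u/s}$ for $1\le s\le2$. Apply Lemma \ref{lem:type} with $1/s'=\alpha_j+\delta$ and with $1/s'=\alpha_j-\delta$, and take the better bound for each $l$. On the tiles over these intervals, $f_j^h[\,\cdot\,]$ then satisfies the hypothesis of Proposition \ref{prop:envelope} with
\[
c_j(l)=Ch2^{-u/p_j}\,2^{-\delta|l-u|}.
\]
For $j\in S_*\setminus A$, Lemma \ref{lem:type} allows us to take $c_j$ constant.

Apply Proposition \ref{prop:envelope} for each choice of $(h_j,u_j)_{j\in A}$. The space intervals of the corresponding multitiles lie in $\bigcap_{j\in A}U_{j,h_j,u_j}$. With
$e_j(u,x):=\sum_hh2^{-u/p_j}\one_{U_{j,h,u}}(x)$, we obtain
\[
\Lambda(\bP)\lesssim\int_{U(\bP)}\prod_i\sum_l\prod_{j\in A\cap S_i}\sum_u2^{-\delta|l-u|}e_j(u,x)\,dx
\lesssim\int_{U(\bP)}\prod_{j\in A}\|e_j(\cdot,x)\|_{\ell^2}\,dx .
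\]
The last step follows from the inequalities of Young and H\"older, since each $A\cap S_i$ has at least two elements.

A sum of distinct terms of a geometric progression is comparable to its largest term. Using this first in $h$ and then in $u$, we find
\[
\sum_ue_j(u,x)^2\lesssim\sum_h\sum_u(h2^{-u/p_j})^2\one_{U_{j,h,u}}(x)\lesssim\sum_h\ \sup_{I\in\cI(\bP),\,I\ni x}\langle f_j^h\rangle_{p_j,I}^2 .
\]
This is at most $CM_j^*f_j(y)^2$ for every $y$ in the smallest interval of $\cI(\bP)$ containing $x$. So it is $O(1)$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{th:main}(b)]
If \eqref{eq:strong} holds, use part (a). Otherwise normalize $\|f_j\|_{p_j}=1$ for $j<n$, and put
$\Phi=\sum_{j<n,\,p_j<\infty}(M_j^*f_j)^{p_j}$.
Then $\|\Phi\|_{1,\infty}\lesssim1$. Since $n\notin A$ and $s_n=2$, Proposition \ref{prop:endpoint} and homogeneity give \eqref{eq:local}. As $p<1$, Lemma \ref{lem:global} gives the weak type bound.
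\end{proof}

\section{Counterexamples}

The best constants in \eqref{eq:mikhlin} make $\cM(\Gamma')$ a Fr\'echet space. Convergence of symbols in this space implies uniform convergence of $T_m(f)$ for each tuple $f$ of Schwartz functions. Thus the strong and weak operator quasinorms are lower semicontinuous in $m$. By Baire's theorem, if one of them is finite for all $m$, then it is bounded on bounded subsets of $\cM(\Gamma')$.

In both subsections we are given a set $S$ with $r:=d(S)\ge1$, and we put $V=\Gamma'\cap\R^S$. We remove from $S$ the indices whose coordinate vanishes on $V$. This preserves $d(S)$ and does not increase $\#S$ or $\alpha(S)$. We write $z$ for the orthogonal projection of $\xi\in\Gamma$ to $\Gamma\cap V^\perp$, so that
\[
\dist(\xi,\Gamma')\le\dist(\xi,V)=|z| .
\]
From now on, $\psi\ge0$ is a smooth function supported in $[1/2,2]$ and equal to $1$ on $[2/3,4/3]$.

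\subsection{Symbols with no estimates}

We test on chirps, as was done in \cite{MTT2,M,K1}. Each symbol below is, as a function of $\xi_1,\dots,\xi_{n-1}$, the Fourier transform of a finite measure. So $T_m(g)(x)=\int\prod_jg_j(x+\tau_j)\,d\mu(\tau)$ makes sense for bounded continuous inputs.

\begin{lemma}\label{lem:baire}
Let $(m_L)$ be a bounded sequence of such symbols in $\cM(\Gamma')$. Let $g_j^L$ be smooth functions with $|g_j^L|\le2$ and with derivatives of polynomial growth. Suppose that $|T_{m_L}(g^L)|\ge\lambda_L$ on a periodic set of density at least $1/8$, where $\lambda_L\to\infty$. Then the conclusion of Theorem \ref{th:none} holds.
\end{lemma}

\begin{proof}
Put $f_j^L(x)=g_j^L(x)e^{-x^2/N^2}$. By dominated convergence, $T_{m_L}(f^L)-e^{-(n-1)x^2/N^2}T_{m_L}(g^L)$ tends to zero uniformly as $N\to\infty$. For a suitable $N=N_L$, we thus have $|T_{m_L}(f^L)|\ge e^{-n}\lambda_L$ on a set of measure at least $N_L/8$.

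For integers $C\ge1$, the sets
\[
X_C=\big\{m:\ |\{|T_m(f^L)|>C\}|\le N_L/20\ \text{ for all }L\big\}
\]
are closed in $\cM(\Gamma')$. Since $\|f_j^L\|_q\lesssim N_L^{1/q}$, any symbol that satisfies some weak type estimate belongs to some $X_C$. If these sets covered $\cM(\Gamma')$, one of them would have an interior point. All $m_L$ would then lie in a fixed multiple of $X_C-X_C$. This would give $|\{|T_{m_L}(f^L)|>C'\}|\le N_L/10$ with $C'$ independent of $L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:none}]
We have $\#S\le2r$.

\textbf{The case $r\ge2$.} Choose $c\in V$ with $c_j\ne0$ for all $j\in S$. Let $E=\Gamma\cap c^\perp$ and $H=E\cap\R^S$. Let $Q$ be the symmetric operator on $E$ with $\langle Q\tau,\tau\rangle=\sum_jc_j\tau_j^2$. Thus $Q\tau$ is the projection to $E$ of the vector $(c_j\tau_j)_j$, which lies in $\Gamma\cap\R^S$. Hence the range of $Q$ is contained in $H$.

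The range is in fact all of $H$. Given $\xi\in H$, put $\tau_j=\xi_j/c_j$ on $S$ and $\tau_j=0$ elsewhere, and subtract a multiple of $(1,\dots,1)$ to land in $\Gamma$. The resulting $\tau$ lies in $E$, and $(c_j\tau_j)_j$ differs from $\xi$ by a multiple of $c$.

Let $y$ and $\xi_H$ be the projections of $\xi$ to $V\cap c^\perp$ and to $H$, and let $\langle y\rangle=(1+|y|^2)^{1/2}$. Take $0\le\varphi\in C_c^\infty(\R^n)$ equal to $1$ on the unit ball. With $Q^{-1}$ the inverse of $Q$ on $H$, define
\[
m_L(\xi)=e^{i\pi\langle Q^{-1}\xi_H,\xi_H\rangle}\,\varphi(\langle y\rangle z)\,\varphi(y/L).
\]
On the support we have $|\partial^\beta m_L|\lesssim\langle y\rangle^{|\beta|}$ and $\dist(\xi,\Gamma')\lesssim\langle y\rangle^{-1}$. So $(m_L)$ is bounded in $\cM(\Gamma')$.

The symbol $m_L$ is a smooth compactly supported function of $y+z\in E$. Hence $m_L(\xi)=\int_EK(\tau)e^{2\pi i\xi\cdot\tau}\,d\tau$ for a Schwartz function $K$. Take $g_j(x)=e^{i\pi c_jx^2}$. Since $\sum_jc_j=0$ and $\sum_jc_j\tau_j=0$ for $\tau\in E$,
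\[
T_{m_L}(g)(x)=\int_EK(\tau)\prod_{j<n}g_j(x+\tau_j-\tau_n)\,d\tau
=e^{-i\pi c_nx^2}\int_EK(\tau)e^{i\pi\langle Q\tau,\tau\rangle}\,d\tau .
\]
By Fresnel's formula, the last integral is a nonzero constant, independent of $L$, times
\[
\int_Hm_L(\xi)e^{-i\pi\langle Q^{-1}\xi,\xi\rangle}\,d\xi=\int_H\varphi(\langle y\rangle z)\varphi(y/L)\,d\xi .
\]
On $H$, the variable $y$ ranges over a space of dimension $r-1\ge1$, and $z$ over a space of dimension $\#S-1-r\le r-1$. Therefore, for all $x$,
\[
|T_{m_L}(g)(x)|\gtrsim\int_{y\in\R^{r-1},\,|y|\le L}\langle y\rangle^{-(r-1)}\,dy\gtrsim\log L ,
\]
and Lemma \ref{lem:baire} applies.

\textbf{The case $r=1$.} This is the situation of \cite{K2} and \cite[Section 7]{V}. We give a version that covers all exponents and all positions of $S$. Here $n\ge3$ and $S=\{a,b\}$, and we may assume that $a\ne n$. Put $\xi'=(\xi_j)_{j\notin S}$, so that $|\xi'|\sim|z|$. Let $\rho_\nu=\eta4^\nu$, where $0<\eta<4^{-L-1}$, and set
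\[
m_L(\xi)=\sum_{\nu=1}^L\theta_\nu(\xi_a)\,\psi(|\xi'|/\rho_\nu).
\]
The $\theta_\nu$ will be trigonometric polynomials bounded by $2$, with frequencies in $[-1,1]$. By Bernstein's inequality, $(m_L)$ is then bounded in $\cM(\Gamma')$. Take $g_a(x)=e^{i\pi x^2}$. The multiplier $e^{2\pi i\rho\xi}$ acts on it by
\begin{equation}\label{eq:chirp}
g_a(x)\longmapsto g_a(x+\rho)=e^{i\pi\rho^2}e^{2\pi i\rho x}g_a(x).
\end{equation}

Suppose that $b\ne n$. Take $\theta_\nu(\xi)=e^{2\pi i\rho_\nu\xi}$ and $g_b=\overline{g_a}$, and let all other inputs equal $1$. Then $T_{m_L}(g)(x)=\sum_\nu e^{i\pi\rho_\nu^2}e^{2\pi i\rho_\nu x}$. This periodic function has second moment $L$ and fourth moment at most $2L^2$. By the Paley--Zygmund inequality, its modulus is at least $\sqrt{L/2}$ on a set of density at least $1/8$.

Suppose that $b=n$. Consider the Riesz products
\[
G_\nu(x)=\prod_{\mu=1}^{\nu}\big(1+iL^{-1/2}\cos2\pi\rho_\mu x\big),\qquad1\le|G_\nu|\le2 .
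\]
Let one input with index outside $S$ equal $G_L$, and let the remaining ones equal $1$. The multiplier $\psi(|\cdot|/\rho_\nu)$ maps $G_L$ to $G_\nu-G_{\nu-1}$. Take $\theta_\nu=\sqrt L\,\overline{(G_\nu-G_{\nu-1})}$, whose coefficients do not depend on $\eta$. If $\eta$ is small enough, \eqref{eq:chirp} gives
\[
|T_{m_L}(g)(x)|\ge\sqrt L\sum_\nu|G_\nu(x)-G_{\nu-1}(x)|^2-1\ge L^{-1/2}\sum_\nu\cos^2(2\pi\rho_\nu x)-1 .
\]
The last sum lies in $[0,L]$ and has mean $L/2$. So it is at least $L/4$ on a set of density at least $1/3$. In both cases Lemma \ref{lem:baire} applies.
\end{proof}

\subsection{Sharpness of the range}

The single-scale example below is in the spirit of the bilinear examples of \cite{L,CDO}. On the boundary we superpose many scales.

\begin{proof}[Proof of necessity in Theorem \ref{th:main}]
By Theorem \ref{th:none}, we may assume that $2d(S)<\#S$ for all nonempty $S$. Let $S$ be nonempty with $\alpha(S)\le d(S)=r$, and reduce it as above. We show that the weak bound fails if $\alpha(S)<r$, and that the strong bound fails if $\alpha(S)=r$. Put $A=\{j\in S:\alpha_j<1/2\}$. By Lemma \ref{lem:tight}(i), $A$ is nonempty and $n\notin A$.

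\emph{One scale.} Let $h(\xi)=\xi e^{-\pi\xi^2}$, and let $N$ be large. For $j\in[n]$ define
\[
g_j(\xi)=\begin{cases}h(\xi/N),&j\in A,\\ h(\xi/N)e^{-i\pi\xi^2/N},&j\in S\setminus A,\\ h(\xi),&j\notin S,\end{cases}
\qquad
\hat f_j=\begin{cases}N^{-\alpha_j}g_j,&j\in S,\\ g_j,&j\notin S.\end{cases}
\]
For $j\in S\setminus A$ we compute $f_j(x)=i(N\zeta)^{-3/2}xe^{-\pi x^2/\zeta}$, where $\zeta=N^{-2}+iN^{-1}$. Hence
\begin{equation}\label{eq:fj}
f_j(x)=N^{1/p_j}\check h(Nx)\quad(j\in A),\qquad|f_j(x)|\le|x|e^{-x^2}\quad(j\notin A).
\end{equation}
Put $m(\xi)=\psi(|z|)\prod_{j=1}^n\overline{g_j(\xi_j)}$. Its derivatives are bounded uniformly in $N$, and $|z|\le2$ on its support. So these symbols form a bounded subset of $\cM(\Gamma')$.

Write $\xi=y+z$ with $y\in V$. Let $\lambda=N^{r-\alpha(S)}$ and $F=T_m(f_1,\dots,f_{n-1})$. Then
\begin{equation}\label{eq:pairing}
\int Ff_n=CN^{-\alpha(S)}\iint\psi(|z|)\prod_j|g_j(y_j+z_j)|^2\,dy\,dz\gtrsim\lambda .
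\end{equation}
To see this, rescale $y$ by $N$ and apply Fatou's lemma. The limit is positive, because no coordinate in $S$ vanishes on $V$ and no coordinate outside $S$ vanishes on $\Gamma\cap V^\perp$.

Next, $\|F\|_2\lesssim\lambda$. Indeed, for $\|f\|_2=1$ we have
\[
\Big|\int Ff\Big|\lesssim N^{-\alpha(S\setminus\{n\})}\iint\psi(|z|)\,e^{-|y|^2/N^2}|\hat f(y_n+z_n)|\,dy\,dz .
\]
If $n\in S$, the double integral is $O(N^{r-1/2})$ by the Cauchy--Schwarz inequality in $y_n$, and $\alpha_n=1/2$. If $n\notin S$, it is $O(N^r)$ by the same inequality in $z_n$.

Together with \eqref{eq:pairing} and the bound \eqref{eq:fj} for $f_n$, this yields $c>0$, independent of $N$, such that
\begin{equation}\label{eq:lower}
\big|\{x:\ c\le|x|\le1/c,\ |F(x)|\ge c\lambda\}\big|\ge c .
\end{equation}
Since $\|f_j\|_{p_j}\lesssim1$ for $j<n$, the weak type bound for all symbols forces $\lambda\lesssim1$. This is false if $\alpha(S)<r$.

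\emph{Many scales.} Now let $\alpha(S)=r$, so that $\lambda=1$. Fix a large $N_1>\max(4,c^{-2})$. For $1\le\nu\le L$, perform the construction with $N=N_\nu:=N_1^\nu$, and rescale it:
\[
m_\nu(\xi)=m(N_\nu\xi),\qquad f_{j,\nu}(x)=N_\nu^{-1/p_j}f_j(x/N_\nu).
\]
For $j\in A$ we have $f_{j,\nu}=\check h$ for every $\nu$. By \eqref{eq:lower}, the functions $F_\nu=T_{m_\nu}(f_{1,\nu},\dots,f_{n-1,\nu})$ satisfy $|F_\nu|\ge cN_\nu^{-1/p}$ on pairwise disjoint sets of measure at least $cN_\nu$.

Take independent random signs, and let
\[
\tilde m=\sum_\nu\epsilon_{0,\nu}m_\nu,\qquad\tilde f_j=\check h\quad(j\in A),\qquad\tilde f_j=\sum_\nu\epsilon_{j,\nu}f_{j,\nu}\quad(j\notin A,\ j<n).
\]
Since $m_\nu$ is supported where $|z|\sim1/N_\nu$, the symbols $\tilde m$ lie in a bounded subset of $\cM(\Gamma')$ that does not depend on $L$. The sum $\sum_\nu(|x|/N_\nu)e^{-x^2/N_\nu^2}$ is bounded. Thus \eqref{eq:fj} and H\"older's inequality give $\|\tilde f_j\|_{p_j}\lesssim L^{1/p_j}$ for $j\notin A$, also when $p_j=\infty$.

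Khintchine's inequality, applied to each sequence of signs in turn, gives $\mathbb E|T_{\tilde m}(\tilde f)(x)|^p\gtrsim\max_\nu|F_\nu(x)|^p$. The strong bound for all symbols would therefore imply
\[
L\lesssim\mathbb E\|T_{\tilde m}(\tilde f)\|_p^p\lesssim L^{1-p\sum_{j\in A}1/p_j},
\]
which is false for large $L$.
\end{proof}

\end{document}
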